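\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Kh}{\widetilde{Kh}}
\newcommand{\BN}{\widetilde{BN}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Knot concordance and crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}
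\subjclass[2020]{57K10, 57K18, 57N70, 14K25}
\keywords{Knot concordance, crossing number, alternating knots, Khovanov homology, theta groups}

\begin{abstract}
We ask which knots have the fewest crossings in a smooth concordance class. We prove that an alternating knot minimizes the crossing number in its class, and is the only minimizer up to mutation, provided that the first homology of its branched double cover survives in every rational homology cobordism. This applies to all alternating knots with squarefree determinant and to all special alternating knots. It also shows that each class in the subgroup generated by $2$-bridge knots contains exactly one knot of minimal crossing number. More strongly, the Khovanov homology of any of these knots is a summand of that of every knot concordant to it. The proof deforms Khovanov homology to a space of theta functions, on which concordances act as intertwiners of a Heisenberg group.
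\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two knots are \emph{concordant} if they cobound a smooth annulus in $S^3\times[0,1]$. We write $c(K)$ for the crossing number of a knot $K$ and $\Sigma(K)$ for its branched double cover. A $\Q$-homology sphere $Y$ will be called \emph{rigid} if the map $H_1(Y)\to H_1(W)$ is injective for every smooth $\Q$-homology cobordism $W$ starting at $Y$. A knot $K$ is \emph{rigid} if $\Sigma(K)$ is.

Kauffman, Murasugi and Thistlethwaite \cite{Kau,Mur,Thi} proved Tait's conjecture that a reduced alternating diagram has the fewest crossings among all diagrams of its knot. Our aim is to compare it with all diagrams of all concordant knots. Some hypothesis is needed, since nontrivial alternating knots can be slice, and rigidity turns out to be enough.

\begin{theorem}\label{thm:main}
Let $K$ be a rigid alternating knot, and let $J$ be any knot concordant to $K$. Then
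\[
c(J)\geq c(K),
\]
and if equality holds, then $J$ is an alternating mutant of $K$. Moreover, an alternating knot $K$ is rigid in each of the following cases:
\begin{enumerate}
\item $\det(K)$ is squarefree;
\item $K$ is special alternating;
\item $K$ is a connected sum of $2$-bridge knots and $\Sigma(K)$ is reduced in the sense of \cite[Definition~2.2]{ACP}.
\end{enumerate}
\end{theorem}

Here is an outline of the proof. To a knot diagram we attach a line bundle on a power of an elliptic curve, using the Goeritz matrix. Its cohomology $\cH$ is filtered, and is the abutment of a spectral sequence starting at reduced Khovanov homology. A concordance induces a filtered map on $\cH$. The space $\cH$ also has a symmetry which does not preserve the filtration: it is an irreducible representation of Mumford's theta group, a Heisenberg group built from the characters of $H_1(\Sigma(K))$. If a character extends over the branched cover of a concordance, then the corresponding operator preserves the kernel of the concordance map. For a rigid knot all characters extend, so the map is either zero or injective. Rasmussen's work excludes the first possibility. The crossing number is then read off from the length of the filtration.

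Building on Lisca's classification \cite{Lis1,Lis2}, Aceto, Celoria and Park \cite[Corollary~1.7]{ACP} found a canonical representative for each class in the subgroup generated by $2$-bridge knots. Its determinant divides that of every other knot in the class. Theorem~\ref{thm:main} shows that it is also the simplest knot there.

\begin{corollary}\label{cor:2bridge}
Each class in the subgroup of the concordance group generated by $2$-bridge knots contains exactly one knot of minimal crossing number. This knot is the connected sum of $2$-bridge knots in the class whose branched double cover is reduced.
\end{corollary}

For instance, the twist knot with determinant $25$ is algebraically slice, yet every other knot concordant to it needs more than its $14$ crossings.

We deduce Theorem~\ref{thm:main} from a statement about the reduced Khovanov homology $\Kh$ with coefficients in $\F=\Z/2$. A knot is \emph{thin} if $\Kh$ is supported on a single diagonal. Alternating knots, and more generally quasi-alternating knots, are thin \cite{MO}.

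\begin{theorem}\label{thm:Kh}
Let $K$ be a rigid thin knot. Then every concordance from $K$ to a knot $J$ induces a bigraded injection $\Kh(K)\hookrightarrow\Kh(J)$.
\end{theorem}

Levine and Zemke \cite{LZ} proved such an injection for ribbon concordances, and Gordon \cite{Gor} asked whether a knot that is minimal for ribbon concordance lies below its whole concordance class. Motivated by this, Lobb \cite{Lob} conjectured that every class contains a knot whose Khovanov homology is a summand of that of all the others, and he proved this with rational coefficients for the class of $T_{4,5}$. Earlier, Daemi and Scaduto \cite{DS} obtained results of the same kind for the singular instanton homology of torus knots. Theorem~\ref{thm:Kh} confirms the mod $2$ form of Lobb's conjecture for the class of every rigid thin knot, and so on the entire subgroup generated by $2$-bridge knots.

The Jones polynomial $V_K$ is not a concordance invariant. Nevertheless we obtain the following.

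\begin{corollary}\label{cor:jones}
Let $K$ be a rigid thin knot and let $J$ be concordant to $K$. Then $c(J)$ is at least the span of $V_K$. If $J$ is thin, then each coefficient of $V_J$ is at least as large in absolute value as the corresponding coefficient of $V_K$. In particular, concordant quasi-alternating knots with squarefree determinants have the same Jones polynomial.
\end{corollary}

Our spectral sequence is modelled on those of Ozsv\'ath and Szab\'o \cite{OS05} and of Daemi \cite{Dae}, which also pass from Khovanov homology to an invariant of the branched double cover. We expect it to be mirror to Daemi's, but we do not use any such comparison. The treatment of Reidemeister moves is an idea of Baldwin, Hedden and Lobb \cite{BHL}. The additional ingredient here is the action of the theta group.

Whether every $\Q$-homology cobordism class has a member with minimal first homology was asked in \cite[Question~1.11]{ACP}, and we do not settle this. We also leave open the following.

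\begin{question}
Does the concordance class of an arbitrary alternating knot have a unique minimizer of the crossing number, up to mutation?
\end{question}

\subsection*{Organization of the paper}
Section~\ref{sec:rigid} gives examples of rigid knots and reduces Theorem~\ref{thm:Kh} to a statement about self-concordances, Theorem~\ref{thm:self}. The spectral sequence and its concordance maps are constructed in Section~\ref{sec:networks}. We prove Theorem~\ref{thm:self} in Section~\ref{sec:proof}. In Section~\ref{sec:consequences} we treat the case of equality in Theorem~\ref{thm:main} and derive the corollaries.

\subsection*{Notation and conventions}
Manifolds are smooth and oriented, and homology is integral unless stated otherwise. Diagrams are based. Equivalently, we work with long knots and concordances of long knots, which does not change the concordance relation. The branched double cover of a concordance $C$ is denoted by $\Sigma(C)$; it is a $\Z/2$-homology cobordism. The map $\Kh(C)$ depends only on the isotopy class of $C$ \cite{Jac,BN}. A diagram $D$ has $n_+(D)$ positive and $n_-(D)$ negative crossings. Mutants are regarded as unoriented knots.

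\section{Rigid knots}\label{sec:rigid}

Recall that for a $\Q$-homology cobordism $W$, the kernel of $H_1(\partial W)\to H_1(W)$ is a metabolizer for the linking form, so its order is $|H_1(\partial W)|^{1/2}$. Recall also that the correction terms $d$ of the two ends agree in any spin$^c$ structure on $W$ \cite{OS03}. We identify $H_1$ and $H^2$ of a $3$-manifold by duality.

\begin{lemma}\label{lem:d}
Suppose that $H_1(Y)$ has odd order, and let $\s_0$ be the spin structure of $Y$. Let $W$ be a $\Q$-homology cobordism from $Y$ to $Y'$, and let $M$ be the kernel of $H_1(Y)\to H_1(W)$. Then the linking form vanishes on $M$, and $d(Y,\s_0+x)=d(Y,\s_0)$ for all $x\in M$.
\end{lemma}
\begin{proof}
The first claim holds because $M$ lies in a metabolizer. The spin$^c$ structures on $Y$ that extend over $W$ form a coset which is invariant under conjugation. As $H_1(Y)$ has odd order, this coset contains $\s_0$. Let $\mathfrak{t}$ be an extension of $\s_0$. An element $x\in M$ is the boundary of some $\xi\in H_2(W,Y)\cong H^2(W,Y')$. Then $\mathfrak{t}+\xi$ restricts to $\s_0+x$ on $Y$ and agrees with $\mathfrak{t}$ on $Y'$.
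\end{proof}

\begin{proposition}\label{prop:examples}
The knots listed in Theorem~\ref{thm:main} are rigid. So is every knot with squarefree determinant.
\end{proposition}
\begin{proof}
Let $W$ and $M$ be as in Lemma~\ref{lem:d}, with $Y=\Sigma(K)$. If $\det(K)$ is squarefree, then every subgroup of $H_1(Y)$ is an orthogonal summand, so $M=0$.

Suppose that $K$ is special alternating. After mirroring if necessary, the Goeritz form of the orientable checkerboard surface is even and negative definite, say of rank $b$. By \cite[Section~3]{OS05}, $d(Y,\s)$ is the maximum of $(\xi^2+b)/4$ over the characteristic covectors $\xi$ representing $\s$. The zero covector is characteristic and represents $\s_0$. Hence $d$ takes the value $b/4$ only at $\s_0$, and $M=0$.

Finally, let $Y$ be a reduced connected sum of lens spaces, let $P$ be its canonical negative definite plumbing, and let $X=P\cup_Y W$. By \cite[Proposition~4.1]{ACP}, the lattices $H_2(P)$ and $H_2(X)/\Tors$ are isomorphic. They therefore have the same determinant, and the inclusion of the first in the second is onto. By the Mayer--Vietoris sequence, $M$ is the image of the map $H_2(X)\to H_1(Y)=H_2(P)^*/H_2(P)$ given by intersection numbers. This map vanishes on $H_2(P)$ and on torsion classes, so $M=0$.
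\end{proof}

We now fix conventions for Khovanov homology \cite{Kho}. A state $s$ of a diagram is a choice of $0$- or $1$-smoothing at each crossing, and $|s|$ is the number of $1$-smoothings. The reduced complex is the sum over all states of the algebras
\[
\F[x_\gamma]/(x_\gamma^2,\,x_{\gamma_0}),
\]
where $\gamma$ ranges over the circles of the state and $\gamma_0$ is the based circle. A merge of $\gamma$ and $\gamma'$ induces the quotient map $x_\gamma=x_{\gamma'}$. A split into $\gamma$ and $\gamma'$ induces multiplication by $x_\gamma+x_{\gamma'}$. A monomial of degree $m$ in a state with $\ell$ circles has gradings
\[
h=|s|-n_-,\qquad q=|s|+\ell-1-2m+n_+-2n_-.
\]
Thus $\Kh$ is supported in $-n_-\leq h\leq n_+$, and a knot is thin when $q-2h$ is constant on $\Kh$. The next lemma is well known.

\begin{lemma}\label{lem:extreme}
Let $D$ be a knot diagram with $c$ crossings, whose all-$0$ and all-$1$ states have $\ell_0$ and $\ell_1$ circles. Then $\Kh$ is nonzero in both degrees $h=-n_-(D)$ and $h=n_+(D)$ if and only if $D$ is adequate. In this case both groups are one-dimensional, and their values of $q-2h$ differ by $c+2-\ell_0-\ell_1$.
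\end{lemma}
\begin{proof}
Splits are injective and merges are surjective. So the bottom group vanishes unless every edge leaving the all-$0$ state is a merge, and the top group vanishes unless every edge entering the all-$1$ state is a split. These two conditions define adequacy. Suppose that they hold. Since $D$ is connected, the sums $x_\gamma+x_{\gamma'}$ associated with the crossings generate the maximal ideal in each extreme state. Hence the bottom group is spanned by the product of all the $x_\gamma$ with $\gamma\neq\gamma_0$, and the top group is spanned by $1$. Up to a common constant, their values of $q-2h$ are $1-\ell_0$ and $\ell_1-1-c$.
\end{proof}

The following is the precise form of Theorem~\ref{thm:Kh}. It is proved in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:self}
Let $C$ be a concordance from a thin knot $K$ to itself. If the inclusion of the initial end induces an injection $H_1(\Sigma(K))\to H_1(\Sigma(C))$, then $\Kh(C)$ is an isomorphism.
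\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Kh}, assuming Theorem~\ref{thm:self}]
Follow the given concordance by its reverse. The composite is a concordance from $K$ to itself, to which Theorem~\ref{thm:self} applies because $K$ is rigid.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main}]
Let $D$ be a reduced alternating diagram of $K$, and let $D'$ be any diagram of $J$. Since $D$ is adequate, Lemma~\ref{lem:extreme} and Theorem~\ref{thm:Kh} show that $\Kh(J)$ is nonzero in degrees $-n_-(D)$ and $n_+(D)$. Therefore
\begin{equation}\label{eq:npm}
n_-(D')\geq n_-(D)\quad\text{and}\quad n_+(D')\geq n_+(D).\qedhere
\end{equation}
\end{proof}

\section{Networks and line bundles}\label{sec:networks}

A \emph{network} is a finite graph $G\subset S^2$, possibly disconnected, whose edges are oriented and labelled by $+$, $-$, $0$ or $\infty$. It comes with a marked corner between a vertex $v_0$ and a face $f_0$. Replace each vertex by a disk, each $\infty$-edge by a flat band and each $\pm$-edge by a half-twisted band, and ignore the $0$-edges. The boundary of the resulting surface is a link diagram $D(G)$, based at the marked corner. We choose the twists so that the $0$-smoothing relabels $+$ by $\infty$ and $-$ by $0$, while the $1$-smoothing does the opposite. Each state $s$ thus gives a crossingless network $G_s$.

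The vertices of $G$ lie in the black regions of a checkerboard shading of $D(G)$, and the faces lie in the white regions. We always shade the region to the left of the base point black. Every diagram comes from a network. A knot diagram comes from its Tait graph, which is connected and has only the labels $\pm$.

Fix an elliptic curve $E$ over $\F$ with origin $o$, and let $\cO_o$ be the skyscraper sheaf at $o$. All functors below are derived. To the four labels we attach the objects
\[
X_0=\cO,\qquad X_\infty=\cO_o,\qquad X_+=\cO(o),\qquad X_-=\cO(-o).
\]
They fit into exact triangles
\begin{equation}\label{eq:triangles}
\cO\to X_+\to\cO_o\xrightarrow{\ \psi\ }\cO[1],
\qquad
\cO_o[-1]\to X_-\to\cO\xrightarrow{\ \phi\ }\cO_o.
\end{equation}
We regard $X_\pm$ as objects of the filtered derived category \cite[Section~3.1]{BBD}, with $\gr^1$ the first term and $\gr^0$ the third term of the triangle. The objects $X_0$ and $X_\infty$ are placed in filtration degree $0$.

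\begin{definition}\label{def:H}
Let $G$ be a network with vertex set $V$. Put $A_G=\{z\in E^V\mid z_{v_0}=o\}$. For an edge $e$ from $u$ to $v$, let $\delta_e\colon A_G\to E$ be the map $z\mapsto z_v-z_u$, and let $X_e$ be the object attached to the label of $e$. We define
\[
X(G)=\bigotimes_e\delta_e^*X_e,\qquad \cH(G)=\mathbb{H}^*(A_G,X(G)).
\]
The tensor product filtration, shifted by $-n_-$ when $D(G)$ is oriented, gives a decreasing filtration $F^h\cH(G)$ and a spectral sequence converging to $\cH(G)$.
\end{definition}

The orientations of the edges are immaterial, since each $X_e$ is invariant under $z\mapsto -z$. The $E_1$ page is the sum of the spaces $\cH(G_s)$ over all states, and its differential is the sum of the maps induced by $\phi$ and $\psi$ at the crossings. There are no signs, as we work in characteristic $2$.

To identify this page, it is convenient to index variables by regions. For a crossingless network $G$, let $R(G)$ be the commutative $\F$-algebra with a generator $y_r$ for each region $r$ of $D(G)$. The relations are $y_r^2=0$ for all $r$, and $y_r=0$ for the two regions at the base point. The regions and circles form a tree. So we can identify $R(G)$ with the Khovanov algebra of $D(G)$ by setting $x_\gamma=y_r+y_{r'}$, where $r$ and $r'$ are the two sides of $\gamma$. In these terms, a merge joins two regions $r,r'$ and imposes $y_r=y_{r'}$. A split cuts a region into $r,r'$ and multiplies by $y_r+y_{r'}$.

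\begin{proposition}\label{prop:E1}
For a crossingless network $G$, the space $\cH(G)$ is a free graded $R(G)$-module of rank one, with each $y_r$ acting in degree $1$. Identify it with $R(G)$ by means of its unique homogeneous generator. Then the maps induced by $\phi$ and $\psi$ at an edge are the Khovanov merge and split maps.
\end{proposition}
\begin{proof}
We first construct the action. Let $\alpha\in H^1(E,\cO)$ and $\beta\in\Ext^1(\cO_o,\cO_o)$ be the nonzero elements. For a vertex $v$, let $y_v$ be multiplication by the pullback of $\alpha$ under $z\mapsto z_v$. For an $\infty$-edge $e$, let $b_e$ be the operator induced by $\beta$ on the factor $\delta_e^*\cO_o$, and put $b_e=0$ for a $0$-edge. These operators commute and have square zero.

If an $\infty$-edge $e$ joins $u$ and $v$, then $y_u+y_v$ is multiplication by $\delta_e^*\alpha$. This vanishes because $\alpha$ acts trivially on $\cO_o$. So $y_v$ depends only on the black region containing $v$.

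Next, we claim that the sum of the $b_e$ over the non-loop edges at a vertex $v$ vanishes on $\cH(G)$. For $v\neq v_0$, translate the coordinate $z_v$ by the nonzero tangent vector of $E$ at $o$. This gives a deformation of $X(G)$ over $\F[\varepsilon]/(\varepsilon^2)$. The class of the corresponding deformation of $\cO_o$ is $\beta$, so the class of the deformation of $X(G)$ is the sum in question. Translation is an automorphism, so the hypercohomology of the deformation is free over $\F[\varepsilon]/(\varepsilon^2)$. Its connecting homomorphism therefore vanishes, as claimed. The relation at $v_0$ is the sum of the others.

For a face $f$, let $y_f$ be the sum of the $b_e$ over the edges crossed by a path from $f_0$ to $f$. By the claim this is independent of the path, and it depends only on the white region containing $f$. This defines the action of $R(G)$.

Deleting a $0$-edge does not change $X(G)$. If $e$ is a non-loop $\infty$-edge, then $\delta_e^*\cO_o$ is the structure sheaf of $A_{G/e}\subset A_G$, so the projection formula gives $\cH(G)\cong\cH(G/e)$. Both identifications respect the operators. To prove freeness we may thus assume that $G$ has $n$ vertices and that its edges are $l$ loops labelled $\infty$. Then
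\[
\cH(G)=H^*(E^{n-1},\cO)\otimes(\F[1]\oplus\F)^{\otimes l}.
\]
The first factor is the exterior algebra on the $y_v$ with $v\ne v_0$. For each loop $e$, the operator $b_e$ carries the corresponding summand $\F[1]$ isomorphically onto $\F$. The $b_e$ and the $y_f$ span the same space of operators, so $\cH(G)$ is free of rank one.

Finally, consider the map induced by $\phi$ or $\psi$ at an edge $e$. We have $\beta\phi=0$ and $\psi\beta=0$, because $\Ext^1(\cO,\cO_o)=0=\Ext^2(\cO_o,\cO)$. So the map commutes with all the $y_v$ and $y_f$. After contracting the other $\infty$-edges until they are all loops, there are two cases. If $e$ is not a loop, then $\phi$ induces the restriction $H^*(A_G,\cO)\to H^*(A_{G/e},\cO)$ on the first factor, which is onto, and $\psi$ induces its Serre dual. If $e$ is a loop, then $\phi$ and $\psi$ induce the inclusion $\F\to\F[1]\oplus\F$ and the projection $\F[1]\oplus\F\to\F[1]$.

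Hence the map is surjective for a merge and injective for a split. In the first case it sends the generator to the generator. In the second case it sends the generator to a homogeneous element which generates the annihilator of $y_r+y_{r'}$, and the only such element is $y_r+y_{r'}$.
\end{proof}

\begin{corollary}\label{cor:ss}
The $E_1$ page for $G$ is the reduced Khovanov complex of $D(G)$, with filtration degree $h$ and with cohomological degree $h-q/2$ plus a constant. If $D(G)$ represents a thin knot $K$, then $\gr\cH(G)=\Kh(K)$.
\end{corollary}
\begin{proof}
Each $y_r$ and each edge map raises both the cohomological degree and $h-q/2$ by one. The edge maps are nonzero, so these two gradings differ by a constant. For a thin knot the $E_2$ page lies in one cohomological degree, and the spectral sequence collapses.
\end{proof}

As an example, take two vertices joined by three $+$-edges, which gives a trefoil. Then $\cH=H^0(E,\cO(3o))$, filtered by the order of the pole. The orders $0,2,3$ correspond to the three generators of $\Kh$.

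We turn to concordances. We use the following moves on networks and their inverses:
\begin{enumerate}
\item[(M1)] add a $0$-edge;
\item[(M2)] contract a non-loop $\infty$-edge;
\item[(M3)] change a label from $0$ to $\infty$;
\item[(M4)] replace $G$ by $G\vee U$, where $D(U)$ is the split union of a crossingless based circle and a diagram of an unlink.
\end{enumerate}
In (M4), the network $U$ is placed in a face $f$ of $G$, and its base vertex is identified with a vertex $v$ on the boundary of $f$. The moves (M1) and (M2) do not change the diagram, and (M3) is a saddle. The move (M4) adds a split unlink diagram, and it represents births followed by Reidemeister moves on the new components.

\begin{lemma}\label{lem:movie}
Let $C$ be a concordance from $D(G)$ to $D(G')$. After an isotopy, $C$ is presented by a sequence of these moves from $G$ to $G'$.
\end{lemma}
\begin{proof}
Choose a movie of $C$ away from the base point. The vertices and $\infty$-edges of a network form a spine of the black regions, with legs at the crossings and at the base point. Two such spines are related by contractions and expansions (see \cite{Hat}). So two networks with the same diagram are related by (M1) and (M2). With a suitable spine, a saddle is a move (M3), and a birth or a death is a move (M4).

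For Reidemeister moves we follow \cite{BHL}. Let $T$ be a tangle diagram together with an isotopy to $m$ parallel strands. Create the closure of $T$ by (M4) next to $m$ parallel strands of the diagram, and join it to them by $m$ saddles. This inserts $T$. The saddles cancel the births, so the resulting cobordism is isotopic to the trace of the isotopy. Reversing the process removes $T$. This realizes the first two Reidemeister moves. The third move replaces a $3$-braid word $w$ by an equivalent word $w'$. To realize it, insert $w^{-1}w'$ after $w$ and then remove $ww^{-1}$. This gives the correct trace, since configuration spaces of the plane are aspherical.
\end{proof}

\begin{proposition}\label{prop:maps}
A sequence of moves from $G$ to $G'$ presenting a concordance $C$ induces a map of spectral sequences which equals $\Kh(C)$ on the $E_2$ page. It converges to a filtered map $\Phi\colon\cH(G)\to\cH(G')$.
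\end{proposition}
\begin{proof}
For (M1) and (M2) use the identifications from the proof of Proposition~\ref{prop:E1}. They are filtered, and they induce the identity on the Khovanov complex. For (M3) and its inverse, apply $\phi$ or $\psi$ to the factor of the relabelled edge. By Proposition~\ref{prop:E1}, this induces the saddle map on the Khovanov complex.

For (M4), subtract $z_v$ from the coordinates of the vertices of $U$. This identifies $A_{G\vee U}$ with $A_G\times A_U$ and $X(G\vee U)$ with $X(G)\boxtimes X(U)$, so that
\[
\cH(G\vee U)=\cH(G)\otimes\cH(U).
\]
The $E_2$ page for $U$ is the unreduced Khovanov homology of an unlink, which lies in $h=0$. Hence $\cH(U)$ lies in filtration degree $0$. Its lowest and highest cohomological degrees are one-dimensional, and they correspond to the highest and lowest values of $q$. Let $\Theta$ span the lowest degree, and let $\epsilon$ be the projection onto the highest degree. Over a field, a filtered complex is the direct sum of its cohomology and an acyclic filtered complex. So $\Theta$ and $\epsilon$ are induced by filtered chain maps. We assign $\xi\mapsto\xi\otimes\Theta$ to the move (M4), and $1\otimes\epsilon$ to its inverse.

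The Khovanov maps of these two cobordisms are given by the same formulas, with respect to the usual tensor decomposition of the complex of a split diagram. We must compare that decomposition with ours. For a circle $\gamma$ of the unlink diagram, $x_\gamma$ acts on our tensor product as $1\otimes x_\gamma+y\otimes1$, where $y=y_v+y_f$. Since $y^2=0$, the two decompositions differ by the involution $1+y\otimes\nu$, where $\nu=\sum_\gamma\partial/\partial x_\gamma$. Both $y$ and $\nu$ are chain maps (for $\nu$ see \cite{Shu}), and $\nu$ raises $q$ by $2$. Therefore $\nu\Theta=0$ and $\epsilon\nu=0$ on Khovanov homology, and the maps agree on the $E_2$ page.
\end{proof}

\section{Proof of Theorem~\ref{thm:self}}\label{sec:proof}

From now on we extend scalars to the algebraic closure $k$ of $\F$. The group $E(k)$ is divisible, and it contains cyclic subgroups of every odd order. Translation by a point $z$ is denoted by $t_z$.

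\begin{definition}\label{def:coloring}
A \emph{coloring} $\chi$ of a network $G$ assigns an element of $E(k)$ to each vertex and each face, with value zero at $v_0$ and $f_0$, subject to the following conditions. For an edge $e$, let $z_e$ be the value at its head minus the value at its tail. Let $j_e$ be the value on its left minus the value on its right. We require
\[
j_e=z_e,\qquad j_e=-z_e,\qquad j_e=0,\qquad z_e=0
\]
according as the label of $e$ is $+$, $-$, $0$ or $\infty$.
\end{definition}

A coloring is thus a function on the regions of $D(G)$. Colorings of two networks related by a move are \emph{compatible} if they agree on the vertices and faces that the networks have in common.

Let $P_j=t_j^*\cO(o)\otimes\cO(-o)$, which is additive in $j\in E(k)$. The conditions on a coloring give isomorphisms
\[
t_{z_e}^*X_e\cong X_e\otimes P_{j_e},
\]
each unique up to a scalar. The currents $j_e$ are differences of values on faces, so their signed sum at each vertex is zero. This implies that $\bigotimes_e\delta_e^*P_{j_e}$ is trivial. If $z\in A_G(k)$ denotes the values of $\chi$ on the vertices, we obtain an isomorphism $t_z^*X(G)\cong X(G)$. It induces an automorphism $\rho(\chi)$ of $\cH(G)$, well defined up to a scalar. This automorphism preserves the cohomological degree, but in general not the filtration.

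\begin{lemma}\label{lem:intertwine}
Let $\Phi\colon\cH(G)\to\cH(G')$ be the map of a single move, and let $\chi$ and $\chi'$ be compatible colorings. Then $\Phi\rho(\chi)$ is a nonzero scalar multiple of $\rho(\chi')\Phi$.
\end{lemma}
\begin{proof}
This is clear for (M1). For (M2), we have $z_e=0$ on the contracted edge. So $t_z$ preserves $A_{G/e}$, on which $\delta_e^*P_{j_e}$ is trivial, and the two operators correspond under the projection formula. For (M3), compatibility forces $z_e=j_e=0$ on the relabelled edge. So the isomorphism chosen for this edge can be taken to be the identity, which commutes with $\phi$ and $\psi$.

For (M4), a coloring of $G\vee U$ gives a coloring $\chi$ of $G$, and also a coloring $\chi_U$ of $U$ by subtracting the values at $v$ and $f$. Its operator is $\rho(\chi)\otimes\rho(\chi_U)$. Since $\rho(\chi_U)$ is invertible and preserves the cohomological degree, it multiplies $\Theta$ and $\epsilon$ by nonzero scalars.
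\end{proof}

\begin{lemma}\label{lem:dehn}
If $D(G)$ represents a knot $K$, then the colorings of $G$ correspond bijectively to the homomorphisms $H_1(\Sigma(K))\to E(k)$. If a sequence of moves presents a concordance $C$, then a homomorphism $H_1(\Sigma(C))\to E(k)$ determines compatible colorings of all the networks in the sequence. At the two ends, these correspond to its restrictions.
\end{lemma}
\begin{proof}
This is the usual correspondence between Dehn colorings and dihedral representations. For both $K$ and $C$, the group of the complement modulo the squares of the meridians is $\pi_1(\Sigma)\rtimes\Z/2$, and the deck transformation acts on $H_1(\Sigma)$ by $-1$. Hence the homomorphisms $H_1(\Sigma)\to E(k)$ correspond to the representations of the group of the complement by maps $t\mapsto a\pm t$ of $E(k)$ which send meridians to reflections and the based meridian to $t\mapsto -t$.

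A region $r$ of a diagram gives a loop $g_r$, which passes down through $r$ and up through the white region at the base point. Its image is $t\mapsto a_r-t$ if $r$ is black, and $t\mapsto a_r+t$ if $r$ is white. Let $1,2,3,4$ be the regions around a crossing, with $1$ and $3$ black, and with the overstrand separating $1,4$ from $2,3$. The Dehn relation $g_1g_2^{-1}=g_4g_3^{-1}$ becomes $a_1-a_3=a_4-a_2$. For the opposite crossing the sign on the right changes. These are the conditions of Definition~\ref{def:coloring}, after possibly changing the sign of all the white values. The first claim now follows from the Dehn presentation. Each move in a movie is a product outside a disk, so it carries the loops $g_r$ lying outside that disk to homotopic loops. This gives the second claim.
\end{proof}

Now let $G$ be the Tait graph of a diagram of a knot $K$. Forgetting the filtration, $X(G)$ is a line bundle $\cL$ on $A_G$.

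\begin{proposition}\label{prop:irreducible}
The only subspaces of $\cH(G)=H^*(A_G,\cL)$ that are invariant under all the operators $\rho(\chi)$ are $0$ and $\cH(G)$.
\end{proposition}
\begin{proof}
Identify $E$ with its dual by $j\mapsto P_j$. The homomorphism $z\mapsto t_z^*\cL\otimes\cL^{-1}$ from $A_G$ to its dual is then given by the signed reduced Laplacian of $G$. This is a Goeritz matrix, with determinant $\pm\Delta$, where $\Delta=\det(K)$. Since $\Delta$ is odd, the kernel $K(\cL)$ is a reduced group of order $\Delta^2$.

A point $z$ lies in $K(\cL)$ exactly when the currents $j_e=\pm z_e$ have signed sum zero at each vertex. As $G$ is planar, this holds exactly when they are differences of values on the faces. Hence the colorings of $G$ are the points of $K(\cL)$, and the operators $\rho(\chi)$ give the action of the theta group of $\cL$.

We use two theorems of Mumford \cite[Sections~16 and~23]{Mum} on a line bundle with finite $K(\cL)$. Its total cohomology has dimension $|K(\cL)|^{1/2}=\Delta$, and the commutator pairing of its theta group is a nondegenerate pairing on $K(\cL)$. Choose a maximal isotropic subgroup of $K(\cL)$, which has order $\Delta$, and lift it to the theta group. A nonzero invariant subspace of $\cH(G)$ contains an eigenvector for this lift. By nondegeneracy, the theta group permutes the $\Delta$ characters of the lift transitively. So the subspace has dimension at least $\Delta$.
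\end{proof}

\begin{lemma}\label{lem:nonzero}
For a concordance $C$ from a knot $K$ to itself, $\Kh(C)\neq0$.
\end{lemma}
\begin{proof}
Let $\BN(K)$ be the reduced Bar-Natan homology \cite{BN}. It is the homology of a free graded complex over $\F[H]$ whose reduction modulo $H$ is the reduced Khovanov complex. We have $\BN(K)/\Tors\cong\F[H]$, and a concordance induces a nonzero grading-preserving map on this quotient; this is Rasmussen's argument \cite{Ras}, given over $\F$ in \cite[Section~2]{LS}. For $C$ this map must be the identity. The space $\BN(K)/H\BN(K)$ embeds naturally in $\Kh(K)$ and maps naturally onto $\F[H]/(H)$. So $C$ acts nontrivially on it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:self}]
Let $G$ be the Tait graph of a diagram of $K$. By Lemma~\ref{lem:movie} and Proposition~\ref{prop:maps}, the concordance gives a filtered endomorphism $\Phi$ of $\cH(G)$. Since $K$ is thin, Corollary~\ref{cor:ss} shows that $\gr\Phi=\Kh(C)\otimes k$. So $\Phi\neq0$ by Lemma~\ref{lem:nonzero}.

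Let $\chi$ be a coloring of $G$, viewed as a homomorphism $H_1(\Sigma(K))\to E(k)$ at the initial end. Since $H_1(\Sigma(K))$ injects into $H_1(\Sigma(C))$ and $E(k)$ is divisible, $\chi$ extends to $H_1(\Sigma(C))$. Let $\chi'$ be the restriction of the extension to the other end. By Lemmas~\ref{lem:intertwine} and~\ref{lem:dehn},
\begin{equation}\label{eq:intertwine}
\Phi\rho(\chi)=\lambda\,\rho(\chi')\Phi\qquad\text{for some }\lambda\in k^\times.
\end{equation}
Therefore $\ker\Phi$ is invariant under every $\rho(\chi)$. By Proposition~\ref{prop:irreducible} it is zero.

Thus $\Phi$ is an injective endomorphism of a finite-dimensional space which preserves each $F^h\cH(G)$. It is then an automorphism of each $F^h\cH(G)$, and $\gr\Phi$ is an isomorphism.
\end{proof}

\section{Consequences of Theorem~\ref{thm:self}}\label{sec:consequences}

It remains to treat the case of equality in Theorem~\ref{thm:main}. We use the following theorem of Greene \cite{Gre}: two alternating knots are mutants if and only if the groups $\widehat{HF}$ of their branched double covers are isomorphic as absolutely graded, relatively spin$^c$-graded groups. In that case the covers are homeomorphic.

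\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Suppose that $c(J)=c(K)=c$. We may assume that $c>0$. Let $D$ be a reduced alternating diagram of $K$, and let $D'$ be a diagram of $J$ with $c$ crossings. By \eqref{eq:npm}, the two diagrams have the same numbers $n_+$ and $n_-$.

We first show that $J$ is alternating. By Theorem~\ref{thm:Kh}, $\Kh(J)$ has nonzero classes in degrees $-n_-$ and $n_+$ which lie on the same diagonal. Lemma~\ref{lem:extreme} gives $\ell_0+\ell_1=c+2$ for $D'$. A diagram with this property is a connected sum of alternating diagrams \cite{Tur}. So we may take $D'$ to be alternating, and it is reduced because $c(J)=c$. Moving the base point past a crossing exchanges the two shadings. We can therefore arrange that all edges of the Tait graph $G'$ of $D'$ are labelled $+$. Since $D'$ is reduced, $G'$ has no loops.

Then $X(G')$ is the line bundle $\cL'$ of the effective divisor $\sum_e\ker\delta_e$. Let $\theta$ be its canonical section. The cohomology of $\cL'$ lies in a single degree \cite[Section~16]{Mum}, which is therefore degree $0$. The last step of the filtration of $X(G')$ is the map $\theta\colon\cO\to\cL'$. It follows that
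\[
F^{n_+}\cH(G')=k\,\theta .
\]

Let $C$ be a concordance from $K$ to $J$, let $W=\Sigma(C)$, and let $G$ be the Tait graph of $D$. The map $\Phi\colon\cH(G)\to\cH(G')$ of $C$ is injective, by the proof of Theorem~\ref{thm:self} applied to $C$ followed by its reverse. Also $F^{n_+}\cH(G)\neq0$, by Lemma~\ref{lem:extreme} and Corollary~\ref{cor:ss}. Hence $\theta$ lies in the image of $\Phi$.

Consider a homomorphism $H_1(W)\to E(k)$ that vanishes on $H_1(\Sigma(K))$. Let $\chi'$ be the resulting coloring of $G'$, and let $z$ denote its values on the vertices. The coloring of $G$ is zero, so \eqref{eq:intertwine} shows that $\rho(\chi')$ acts as a scalar on the image of $\Phi$. Thus $\theta$ is an eigenvector of $\rho(\chi')$, and $t_z$ preserves the divisor of $\theta$. Each component $\ker\delta_e$ of this divisor is a subgroup, and its translate by $z$ is again a component. That translate contains the origin, so $\delta_e(z)=0$ for all $e$. Since $G'$ is connected, $z=0$ and hence $\chi'=0$.

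The group $H_1(W)$ has odd order, so homomorphisms to $E(k)$ separate the points of its quotients. We conclude that the image of $H_1(\partial W)$ in $H_1(W)$ equals that of $H_1(\Sigma(K))$. The former has order $(\det(K)\det(J))^{1/2}$. By rigidity, the latter has order $\det(K)$. Therefore $\det(J)=\det(K)$.

The kernel of $H_1(\partial W)\to H_1(W)$ now has order $\det(J)$ and meets $H_1(\Sigma(K))$ trivially. So it is the graph of a homomorphism $H_1(\Sigma(J))\to H_1(\Sigma(K))$. This homomorphism preserves the linking forms, and hence it is an isomorphism. The spin$^c$ structures on $W$ therefore define an affine bijection between the spin$^c$ structures of $\Sigma(K)$ and those of $\Sigma(J)$, which preserves correction terms. Both manifolds are $L$-spaces \cite{OS05}, so Greene's theorem shows that $J$ is a mutant of $K$.

The last assertion of Theorem~\ref{thm:main} is Proposition~\ref{prop:examples}.
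\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2bridge}]
By \cite[Corollary~1.7]{ACP} and its proof, the class contains a connected sum $K$ of $2$-bridge knots for which $\Sigma(K)$ is reduced. This knot is alternating and rigid, so it minimizes the crossing number in the class by Theorem~\ref{thm:main}. Any other minimizer $J$ is a mutant of $K$, so $\Sigma(J)\cong\Sigma(K)$. The prime summands of $J$ correspond to those of $\Sigma(J)$ \cite{KT}, and a $2$-bridge knot is determined by its branched double cover \cite{HR}. Since $2$-bridge knots are reversible, $J=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jones}]
The Jones polynomial is the graded Euler characteristic of $\Kh$. For a thin knot there is no cancellation, so the absolute values of its coefficients are the dimensions of the groups $\Kh$ along the diagonal. In particular, the span of $V_K$ is the difference between the extreme homological degrees of $\Kh(K)$. The first two claims now follow from Theorem~\ref{thm:Kh}. If $K$ and $J$ are both quasi-alternating with squarefree determinant, then both are rigid and thin. Each of $\Kh(K)$ and $\Kh(J)$ then injects into the other, so they are isomorphic as bigraded spaces.
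\end{proof}

\end{document}
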